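\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage{fullpage}
\usepackage{tikz-cd}
\usepackage{enumitem}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\newtheorem{rem}[defi]{Remark}

\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}

\newcommand{\bS}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Spc}{\mathcal{S}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Comod}{\mathsf{Comod}}
\newcommand{\Alg}{\mathsf{Alg}}
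\newcommand{\CAlg}{\mathsf{CAlg}}
\newcommand{\coAlg}{\mathsf{coAlg}}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Tot}{\mathsf{Tot}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\pc}{^{\wedge}_p}

\begin{document}

\title{Coalgebras in spectra and the Freudenthal suspension theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Freudenthal suspension theorem in which cocommutativity takes the place of connectivity. A stable map from a finite complex of dimension less than $2n$ to a nilpotent space of finite type comes from a map of spaces if and only if it is a map of $\E_n$-coalgebras over the sphere spectrum. The bound is optimal for every $n$. It follows that a finite nilpotent complex of dimension less than $2n$ is determined by its Spanier--Whitehead dual as an $\E_n$-ring.
\end{abstract}

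\maketitle

\section{Introduction}

By Freudenthal's theorem, every stable map from a complex of dimension at most $2n-1$ to an $(n-1)$-connected space comes from a map of spaces. If the connectivity hypothesis is dropped, the first obstruction is the diagonal. It makes $\bS[X]=\Sigma^\infty_+X$ a coalgebra, and maps of spaces preserve this structure.

In strict models such as symmetric spectra, coalgebras over the sphere are very close to spaces. P\'eroux and Shipley \cite{PS} showed that they are all cocommutative, because their comultiplications are induced by diagonals. They also observed that this rigidity is lost in the $\infty$-category of spectra (see also \cite{Per}). There, cocommutativity is additional structure, and it comes in stages $\E_1,\E_2,\dots,\E_\infty$. We find the stage at which rigidity returns, in the sense that maps of coalgebras come from spaces. The answer is exactly Freudenthal's range.

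\begin{thm}\label{thm: main}
Let $n\geq 1$, let $X$ be a finite CW complex and let $Y$ be a nilpotent space of finite type.
\begin{enumerate}[label=\upshape\textbf{(\roman*)}]
\item\label{main1} Suppose that $\dim X\leq 2n-1$. A map of spectra $f:\bS[X]\rightarrow\bS[Y]$ is homotopic to $\bS[g]$ for some map $g:X\rightarrow Y$ if and only if it underlies a map of $\E_n$-coalgebras.
\item\label{main2} Suppose that $\dim X\leq 2n-2$. Two maps $g,g':X\rightarrow Y$ are homotopic if and only if $\bS[g]$ and $\bS[g']$ are homotopic as maps of $\E_n$-coalgebras.
\end{enumerate}
\end{thm}

The statement is integral, and $Y$ need not even be simply connected. It shows that in this range cocommutativity of maps is automatic: a stable map which admits an $\E_n$-structure admits an $\E_\infty$-structure. Part \ref{main1} fails in dimension $2n$ for every $n$, because of the Kahn--Priddy map; see Example \ref{ex: KP}. We deduce the following classification.

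\begin{thm}\label{thm: classification}
Let $X$ and $Y$ be nilpotent spaces of finite type such that $\bS[X]$ and $\bS[Y]$ are equivalent as $\E_n$-coalgebras. Then $\tau_{\leq 2n-2}X\simeq\tau_{\leq 2n-2}Y$. If $X$ is a finite complex of dimension at most $2n-1$, then $X\simeq Y$.
\end{thm}

For finite complexes, the hypothesis says that the Spanier--Whitehead duals $\bS^X$ and $\bS^Y$ are equivalent as $\E_n$-rings. The bounds in Theorem \ref{thm: main}\ref{main2} and Theorem \ref{thm: classification} are optimal up to an additive constant. Example \ref{ex: Snaith} gives counterexamples of dimension at most $2n+6$ and $2n+5$ respectively, and we do not determine these two thresholds exactly. The factor $2$ is special to the sphere spectrum. Over $\Z$, or over any commutative ring spectrum in which a nonzero stable stem of positive degree vanishes, the classification already fails in dimension $n$ plus a constant; see Example \ref{ex: coefficients}.

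Earlier integral results use all the stages of cocommutativity. Mandell \cite{Man01, Man06} proved that the $\E_\infty$-algebra of integral cochains determines a nilpotent space of finite type. Yuan \cite{Yuan} embedded simply connected finite complexes in $\E_\infty$-rings with trivializations of their Frobenius actions. For $\E_\infty$-coalgebras, Bachmann and Burklund \cite{BB} removed the finiteness hypothesis from Mandell's $p$-adic theorem, and Nikolaus \cite{Nik} constructed the Frobenius action. The desuspension theorems of Klein \cite{Klein} and Heuts \cite{Heuts} truncate the structure in arity instead. They require compatibility with Tate diagonals, and their ranges are multiples of the connectivity.

The question of what a finite stage remembers was raised for cochains by Mandell \cite{Man10}. Rationally the $\E_1$-structure determines the homotopy type, by Campos, Petersen, Robert-Nicoud and Wierstra \cite{CPRW1, CPRW2}. Over the sphere, Heuts and Land \cite{HL} showed that the $\E_n$-structure of an $n$-fold suspension is trivial. All our counterexamples rest on their theorem, and Theorem \ref{thm: main} is the matching positive result.

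The proof cuts $Y$ into its Postnikov section $B=\tau_{\leq n-1}Y$ and the $(n-1)$-connected fiber $F$ of $Y\rightarrow B$. The $\E_n$-structure is used only to produce a map of spaces $X\rightarrow B$. After that, $f$ is a map of comodules over $\bS[B]$, hence a fiberwise stable map, and the classical Freudenthal theorem for $F$ doubles the range. The link between comodules and spaces over a base is studied by Hess and Shipley in \cite{HS}. Fiberwise stabilization is a classical tool for lifting problems; see for instance \cite{KW}.

In Section \ref{sec: prelim} we fix notation and prove a categorical criterion, Theorem \ref{thm: separable}, for $\E_n$-maps to be $\E_\infty$-maps. Section \ref{sec: Witt} carries out the two steps above at a single prime. In Section \ref{sec: sphere} we assemble the primes, prove Theorems \ref{thm: main} and \ref{thm: classification}, and give the examples.

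\section{Definitions and Preliminaries}\label{sec: prelim}

We work with $\infty$-categories as in \cite{HA}, and we fix $n\geq 1$. We write $\Spc$ for spaces and $\Sp$ for spectra. Commutative means $\E_\infty$. For a commutative ring spectrum $R$, we denote by $R^X$ the commutative algebra of $R$-valued cochains on $X$. A map is $m$-connected if its fibers are $(m-1)$-connected. Nilpotent spaces are connected, and they have finite type if their homotopy groups are finitely generated. We use the basic properties of their $p$-completions $Y\pc$ and rationalizations from \cite{BK, MP}.

\begin{defi}
For a symmetric monoidal $\infty$-category $\C$, the $\infty$-category of \emph{$\E_n$-coalgebras} in $\C$ is:
\[
\coAlg_n(\C)=\Alg_{\E_n}(\C^{\mathsf{op}})^{\mathsf{op}}.
\]
Let $R$ be a $p$-complete commutative ring spectrum. We denote by $\D_R$ the $\infty$-category of $p$-complete $R$-modules with the completed tensor product, and we put $R[Z]=(R\otimes\bS[Z])\pc$. The space of \emph{$\E_n$-points} of a space $Z$ over $R$ is:
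\[
G_n(Z;R)=\Map_{\coAlg_n(\D_R)}(R,R[Z]).
\]
\end{defi}

The functor $R[-]:\Spc\rightarrow\D_R$ is symmetric monoidal, so it lifts to coalgebras and gives a map $Z\rightarrow G_n(Z;R)$ which is natural in $Z$ and $R$. Colimits of coalgebras are formed on underlying objects. Hence:
\begin{equation}\label{eq: points}
\Map_{\coAlg_n(\D_R)}(R[X],R[Z])\simeq\Map(X,G_n(Z;R)).
\end{equation}

\begin{lem}\label{lem: limits}
Let $R\rightarrow R_i$ be a cone over a small diagram of $p$-complete commutative ring spectra. Suppose that $R[Z^m]\rightarrow\lim_iR_i[Z^m]$ is an equivalence for all $m\geq 0$. Then $G_n(Z;R)\rightarrow\lim_iG_n(Z;R_i)$ is an equivalence.
\end{lem}

\begin{proof}
The objects $R[Z^m]$ span a full symmetric monoidal subcategory $\mathcal P$ of $\D_R$. Its mapping spaces are $\Map(Z^l,\Omega^\infty R[Z^m])$, so the symmetric monoidal functor $\mathcal P\rightarrow\lim_i\D_{R_i}$ is fully faithful. The construction $\coAlg_n(-)$ preserves limits and fully faithful functors.
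\end{proof}

Now let $k$ be a field. For a space $K$ and a commutative $k$-algebra $A$, we write $K\otimes A$ for the colimit in $\CAlg_k$ of the constant diagram on $K$ with value $A$.

\begin{defi}
A commutative $k$-algebra $A$ is \emph{$n$-separable} if the fold map $S^{n-1}\otimes A\rightarrow A$ is the localization at an idempotent $e\in\pi_0(S^{n-1}\otimes A)$.
\end{defi}

For $n=1$ these are the separable commutative algebras, whose rigidity is studied by Ramzi in \cite{Ramzi}. The next result extends one of these rigidity properties to all $n$.

\begin{thm}\label{thm: separable}
Let $A$ be a filtered colimit of $n$-separable commutative $k$-algebras. Then the cotangent complex $\bL_{A/k}$ vanishes, and for every commutative $k$-algebra $R$ the forgetful map is an equivalence:
\[
\Map_{\CAlg_k}(A,R)\stackrel{\simeq}\longrightarrow\Map_{\Alg_{\E_n}(\Mod_k)}(A,R).
\]
\end{thm}

Put $\A=\Alg_{\E_n}(\Mod_k)$. We first show that, for commutative targets, tensoring with an $n$-separable algebra behaves like a coproduct in $\A$.

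\begin{lem}\label{lem: centralizer}
Let $A$ be $n$-separable, let $R$ be a commutative $k$-algebra and let $D$ be an object of $\A$. Then restriction is an equivalence:
\[
\Map_\A(A\otimes D,R)\stackrel{\simeq}\longrightarrow\Map_\A(A,R)\times\Map_\A(D,R).
\]
\end{lem}

\begin{proof}
Fix a map $y:A\rightarrow R$ in $\A$, and let $\mathfrak Z(y)$ be its centralizer. By the universal property of centralizers, the map on fibers over $y$ is $\Map_\A(D,\mathfrak Z(y))\rightarrow\Map_\A(D,R)$. So it suffices to show that $\mathfrak Z(y)\rightarrow R$ is an equivalence.

By \cite[Theorem 5.3.1.30]{HA}, the underlying module of $\mathfrak Z(y)$ is the module of maps of $\E_n$-$A$-modules from $A$ to $R$, and the map to $R$ is evaluation at the unit. The $\E_n$-$A$-modules are the left modules over the enveloping algebra $\U_A=\int_{S^{n-1}\times\mathbb R}A$, naturally in the $\E_n$-algebra $A$ \cite[Sections 2 and 3]{Francis}. For a commutative algebra, factorization homology is the tensor with the underlying space \cite[Theorem 5.5.3.8]{HA}. Thus $\U_A\simeq S^{n-1}\otimes A$ acts on $A$ through the fold map, and the same holds for $R$. We must show that the following map is an equivalence:
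\[
\Hom_{\U_A}(\U_A[e^{-1}],R)\longrightarrow\Hom_{\U_A}(\U_A,R)=R.
\]
The action of $\U_A$ on $R$ is restricted along the $\E_1$-map $\U_A\rightarrow\U_R\rightarrow R$. Hence $e$ acts on $\pi_*R$ as multiplication by some $e'\in\pi_0R$. Since $y$ is $\U_A$-linear and unital, we have $e'=e\cdot y(1)=y(e\cdot 1)=1$. So $e$ acts invertibly on $R$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: separable}]
The forgetful functor $U:\CAlg_k\rightarrow\A$ and the cotangent complex commute with filtered colimits. We may therefore assume that $A$ is $n$-separable. Then:
\[
S^n\otimes A\simeq A\otimes_{S^{n-1}\otimes A}A\simeq A,
\]
so every space $\Map_{\CAlg_k}(A,R)$ is $(n-1)$-truncated. Thus the space of derivations $\Map_A(\bL_{A/k},M)$ is $(n-1)$-truncated for every $A$-module $M$. Taking $M=\Sigma^n\bL_{A/k}$ gives $\bL_{A/k}\simeq 0$.

Let $L$ be the left adjoint of $U$, with unit $\eta$ and counit $\varepsilon$. The second claim says that $\varepsilon:LUA\rightarrow A$ is an equivalence. Since $U$ is symmetric monoidal, $L$ is oplax symmetric monoidal and $\eta$ is a transformation of oplax functors (apply \cite[Corollary 7.3.2.7]{HA} to opposite categories). By Lemma \ref{lem: centralizer}, the map $LUA\otimes LD\rightarrow L(UA\otimes D)$ out of the coproduct is an equivalence for every $D$. The oplax structure map is a left inverse of it, by naturality and unitality, so it is an equivalence too.

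Let $\A_0\subseteq\A$ be the full subcategory on the tensor powers of $UA$, including $k$. We have shown that $L$ is strong symmetric monoidal on $\A_0$. There $\eta$ is a symmetric monoidal transformation. Now $A$ is a commutative algebra object of $\CAlg_k$ in a unique way. Hence $UA$ is a commutative algebra object of $\A_0$, and $\eta:UA\rightarrow ULUA$ lifts to a morphism of $\CAlg(\A)$ between objects in the image of:
\[
\CAlg(U):\CAlg(\CAlg_k)\longrightarrow\CAlg(\A).
\]
This functor is an equivalence. Indeed, forgetting the inner algebra structure identifies both sides with $\CAlg_k$, because the tensor product on $\CAlg_k$ is coCartesian and $\E_n$ and $\E_\infty$ are unital \cite[Propositions 3.2.4.7 and 2.4.3.9]{HA}. So there is a map $s:A\rightarrow LUA$ in $\CAlg_k$ with $Us\simeq\eta$.

We get $U(\varepsilon s)\simeq U\varepsilon\circ\eta\simeq\id$, so $\varepsilon s$ is an equivalence. The map $s\varepsilon$ is adjoint to $Us\circ U\varepsilon\circ\eta\simeq\eta$, so it is the identity. Therefore $\varepsilon$ is an equivalence.
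\end{proof}

\section{Coalgebras over Spherical Witt Vectors}\label{sec: Witt}

Fix a prime $p$. Let $k=\overline{\F}_p$ and let $W_p$ be its ring of Witt vectors. Let $\Lambda=\Lambda_p$ be the ring of spherical Witt vectors of $k$ \cite[Example 5.2.7]{Ell}. It is a connective $p$-complete commutative ring spectrum with $\Lambda\otimes\F_p\simeq k$ and $\pi_0\Lambda=W_p$.

Lifting an $\F_p$-basis of $k$ which contains $1$ exhibits $\Lambda$ as a $p$-completed sum of spheres. This has two consequences. The unit $\bS\pc\rightarrow\Lambda$ has a retraction as a map of spectra. Also, for every bounded below spectrum $E$ with finitely generated homotopy groups, we have:
\begin{equation}\label{eq: flat}
\pi_*\big((\Lambda\otimes E)\pc\big)\cong W_p\otimes\pi_*E.
\end{equation}

Our first goal is the following result on truncated spaces.

\begin{thm}\label{thm: truncated}
Let $B$ be an $(n-1)$-truncated nilpotent space of finite type. For every space $X$, the natural map is an equivalence:
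\[
\Map(X,B\pc)\stackrel{\simeq}\longrightarrow\Map_{\coAlg_n(\D_\Lambda)}(\Lambda[X],\Lambda[B\pc]).
\]
\end{thm}

Notice that $\Lambda[B]\rightarrow\Lambda[B\pc]$ is an equivalence of coalgebras. We shall reduce the theorem to Mandell's theorem \cite{Man01}, which states that evaluation is an equivalence:
\begin{equation}\label{eq: Mandell}
B\pc\stackrel{\simeq}\longrightarrow\Map_{\CAlg_k}(k^B,k)
\end{equation}
for every nilpotent space $B$ of finite type; see also \cite[Section 2.6]{DAG}. For $\E_\infty$-structures, the passage from $k$ to $\Lambda$ by deformation theory appears in \cite{Yuan, Riedel}.

\begin{lem}\label{lem: cochains separable}
Let $B$ be as in Theorem {\normalfont\ref{thm: truncated}}. Then $k^B$ is a filtered colimit of $n$-separable commutative $k$-algebras.
\end{lem}

\begin{proof}
Call a space $p$-finite if it is truncated, has finitely many components, and its homotopy groups are finite $p$-groups. By the Eilenberg--Moore theorem, the functor $Z\mapsto k^Z$ carries finite limits of $p$-finite spaces to colimits in $\CAlg_k$ (see \cite{Dwyer} and \cite[Section 2.4]{DAG}). So for $p$-finite $Z$, the fold map $S^{n-1}\otimes k^Z\rightarrow k^Z$ is induced by the inclusion of constant maps $Z\rightarrow\Map(S^{n-1},Z)$. Each fiber of this inclusion is empty or an $n$-fold loop space of $Z$. If $Z$ is $(n-1)$-truncated, it is thus an inclusion of components, and $k^Z$ is $n$-separable.

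Let $\{T_s\}$ be the Bousfield--Kan $\F_p$-tower of $B$. The homotopy groups of each $T_s$ are finite $p$-groups, and $H_*(B;\F_p)\rightarrow\{H_*(T_s;\F_p)\}$ is a pro-isomorphism in each degree \cite[III.6]{BK}. For $i\geq n$, the tower of finite groups $\{\pi_iT_s\}$ has limit $\pi_iB\pc=0$, so it is pro-trivial. Hence $\{T_s\}\rightarrow\{\tau_{\leq n-1}T_s\}$ is a pro-isomorphism on homotopy groups, and so on homology groups \cite[III.3]{BK}. It follows that $k^B$ is the colimit of the algebras $k^{\tau_{\leq n-1}T_s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: truncated}]
Put $Z=B\pc$. Say that a $p$-complete commutative ring spectrum $R$ is \emph{good} if $Z\rightarrow G_n(Z;R)$ is an equivalence. By (\ref{eq: points}), we need to show that $\Lambda$ is good.

First let $R$ be a connective commutative $k$-algebra such that $\pi_0R=k$ and $\pi_*R$ has finite total dimension. Consider the $R$-modules $R\otimes_kV$, where $V$ is connective and finite dimensional in each degree. The $R$-linear dual of such a module is $R\otimes_kV^\vee$. So these modules are reflexive, and duality is fully faithful and strong symmetric monoidal on them. We obtain:
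\[
G_n(Z;R)\simeq\Map_{\Alg_{\E_n}(\Mod_R)}(R\otimes_kk^B,R)\simeq\Map_{\Alg_{\E_n}(\Mod_k)}(k^B,R),
\]
and a point of $Z$ corresponds to evaluation at that point. By Theorem \ref{thm: separable} and Lemma \ref{lem: cochains separable}, the last space is $\Map_{\CAlg_k}(k^B,R)$. The Postnikov tower builds $R$ from $k$ by finitely many square-zero extensions, and $\bL_{k^B/k}\simeq 0$. So this space is $\Map_{\CAlg_k}(k^B,k)$, and $R$ is good by (\ref{eq: Mandell}).

Next let $R$ be a connective commutative $k$-algebra with $\pi_0R=k$ and each $\pi_iR$ finite dimensional. We have $R[Z^m]\simeq\lim_i(\tau_{\leq i}R)[Z^m]$ for connectivity reasons. So $R$ is good by Lemma \ref{lem: limits}.

Finally consider the cosimplicial ring $R^\bullet=\Lambda\otimes\F_p^{\otimes(\bullet+1)}$. Each term is an algebra over $\Lambda\otimes\F_p\simeq k$ of the kind just treated. The $\F_p$-Adams resolution of a bounded below spectrum converges to its $p$-completion \cite[Theorem 6.6]{Bou}, so $\Lambda[Z^m]\simeq\Tot\,R^\bullet[Z^m]$. By Lemma \ref{lem: limits}, $\Lambda$ is good.
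\end{proof}

We now turn to the fibers of a map $q:Y\rightarrow B$, which we denote by $F_\beta$ for $\beta\in B$. Only coassociativity is needed here. For $R$ one of $\bS$, $\bS\pc$ and $\Lambda$, and for a space $F$, let $Q_RF$ be the fiber over $1$ of the map $\Omega^\infty R[F]\rightarrow\Omega^\infty R$ induced by $F\rightarrow *$. There is a natural map $F\rightarrow Q_RF$. A choice of basepoint in $F$ identifies $F\rightarrow Q_\bS F$ with the stabilization map $F\rightarrow\Omega^\infty\Sigma^\infty F$.

\begin{prop}\label{prop: comodules}
Let $q:Y\rightarrow B$ be a map of nilpotent spaces with connected fibers, and let $b:X\rightarrow B$ be any map. There is a map:
\[
\rho:\Map_{\coAlg_1(\D_\Lambda)_{/\Lambda[B]}}(\Lambda[X],\Lambda[Y])\longrightarrow\lim_{x\in X}Q_\Lambda F_{b(x)},
\]
with the following properties.
\begin{enumerate}[label=\upshape\textbf{(\roman*)}]
\item\label{rho1} Its restriction to the space $\Map_{/B}(X,Y)=\lim_{x}F_{b(x)}$ of lifts of $b$ is induced by the maps $F_\beta\rightarrow Q_\Lambda F_\beta$.
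\item\label{rho2} Its composite with the map to $\lim_x\Omega^\infty\Lambda[Y]=\Map_{\D_\Lambda}(\Lambda[X],\Lambda[Y])$ induced by the inclusions $F_\beta\rightarrow Y$ is the forgetful map.
\end{enumerate}
\end{prop}

We need the Eilenberg--Moore theorem with coefficients in $\Lambda$. Let $B^\bullet\times Y$ be the cosimplicial cobar construction on $\{\beta\}\rightarrow B\leftarrow Y$. It is coaugmented by $F_\beta$.

\begin{lem}\label{lem: EM}
For $q$ as in Proposition {\normalfont\ref{prop: comodules}}, the map $\Lambda[F_\beta]\rightarrow\Tot\,\Lambda[B^\bullet\times Y]$ is an equivalence.
\end{lem}

\begin{proof}
For a spectrum $E$, consider the map:
\[
c_E:E\otimes\bS[F_\beta]\longrightarrow\Tot\big(E\otimes\bS[B^\bullet\times Y]\big).
\]
The group $\pi_1B$ acts nilpotently on each $H_i(F_\beta;\F_p)$ \cite[II.4 and II.5]{BK}. Under this hypothesis, Dwyer's theorem \cite{Dwyer} says that $H_i(F_\beta;\F_p)\rightarrow\{\pi_i\Tot_s(\F_p\otimes\bS[B^\bullet\times Y])\}_s$ is a pro-isomorphism for every $i$. It remains one after tensoring with any $\F_p$-vector space. So $c_E$ is an equivalence when $E$ is such a vector space, and therefore when $E=\tau_{\leq i}(\Lambda/p)$. For connective $E$, both sides of $c_E$ are the limits of their values on the Postnikov tower of $E$. Hence $c_{\Lambda/p}$ is an equivalence. This is the reduction modulo $p$ of the map in the statement, whose source and target are $p$-complete.
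\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: comodules}]
Let $\Comod$ be the $\infty$-category of left $\Lambda[B]$-comodules in $\D_\Lambda$. We use the duals of standard facts on modules \cite[Sections 4.2.3, 4.2.4, 4.3.2 and 4.7.2]{HA}. The forgetful functor to $\D_\Lambda$ creates colimits and has the right adjoint $\Lambda[B]\otimes-$. A coaugmented cosimplicial comodule which is split in $\D_\Lambda$ is a limit diagram. Finally, $\D_\Lambda$ acts on $\Comod$ from the right, compatibly with the forgetful functor. For comodules $N$ and $N'$, the functor $M\mapsto\Map(N\otimes M,N')$ is thus represented by an object $h(N,N')$ of $\D_\Lambda$. It comes with a forgetful map $h(N,N')\rightarrow\Hom_{\D_\Lambda}(N,N')$.

A coalgebra over $\Lambda[B]$ is a comodule. This gives a colimit preserving functor:
\[
\Psi:\Spc_{/B}\longrightarrow\coAlg_1(\D_\Lambda)_{/\Lambda[B]}\longrightarrow\Comod.
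\]
For $Z$ in $\Spc_{/B}$, it induces a map from the fiber $Z_\beta=\Map_{/B}(\{\beta\},Z)$ to $\Omega^\infty h(\Psi\{\beta\},\Psi Z)$. The $\Lambda$-linear extension is a map:
\[
\theta_Z:\Lambda[Z_\beta]\longrightarrow h(\Psi\{\beta\},\Psi Z),
\]
natural in $\beta$ and $Z$. Its composite with the forgetful map to $\Lambda[Z]$ is induced by $Z_\beta\rightarrow Z$.

Suppose that $Z=B\times T$. Then $\Psi Z$ is the cofree comodule on $\Lambda[T]$, so the composite:
\[
h(\Psi\{\beta\},\Psi Z)\longrightarrow\Lambda[B\times T]\longrightarrow\Lambda[T]
\]
is an equivalence. It is a left inverse of $\theta_Z$, so $\theta_Z$ is an equivalence. In particular $\theta_B$ is an equivalence.

Now let $Y\rightarrow B^{\bullet+1}\times Y$ be the standard resolution in $\Spc_{/B}$ for the adjunction between the forgetful functor and $B\times-$. It is split in $\Spc$, so $\Psi$ takes it to a limit diagram. Its fiber over $\beta$ is $F_\beta\rightarrow B^\bullet\times Y$. We get a commutative square:
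\[
\begin{tikzcd}
\Lambda[F_\beta]\ar{r}{\theta_Y}\ar{d} & h(\Psi\{\beta\},\Psi Y)\ar{d}{\simeq}\\
\Tot\,\Lambda[B^\bullet\times Y]\ar{r}{\simeq} & \Tot\,h\big(\Psi\{\beta\},\Psi(B^{\bullet+1}\times Y)\big).
\end{tikzcd}
\]
The left map is an equivalence by Lemma \ref{lem: EM}. Hence so is $\theta_Y$.

The space $X$ is the colimit of its points in $\Spc_{/B}$. Therefore $\theta_Y$ and $\theta_B$ identify the map $\Map(\Psi X,\Psi Y)\rightarrow\Map(\Psi X,\Psi B)$ with:
\[
\lim_{x\in X}\Omega^\infty\Lambda[F_{b(x)}]\longrightarrow\lim_{x\in X}\Omega^\infty\Lambda,
\]
and the point $\Psi b$ with the constant $1$. So $\lim_xQ_\Lambda F_{b(x)}$ is the space of comodule maps $\Psi X\rightarrow\Psi Y$ over $\Psi B$. We let $\rho$ send a map of coalgebras over $\Lambda[B]$ to its underlying map of comodules. Both properties hold by the construction of $\theta$.
\end{proof}

\section{Coalgebras over the Sphere Spectrum}\label{sec: sphere}

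Let $B$ be as in Theorem \ref{thm: truncated}. A map of $\E_n$-coalgebras $\bS[X]\rightarrow\bS[B]$ determines a map $X\rightarrow B\pc$ for each prime. We show that these all come from a single map.

\begin{thm}\label{thm: integral}
Let $X$ be a finite complex and let $B$ be an $(n-1)$-truncated nilpotent space of finite type. Let $u:\bS[X]\rightarrow\bS[B]$ be a map of $\E_n$-coalgebras. Then there is a map $b:X\rightarrow B$ such that, for every prime $p$, the base change of $u$ to $\Lambda_p$ is homotopic to $\Lambda_p[b]$ as a map of $\E_n$-coalgebras.
\end{thm}

As in \cite{Man06}, we compare the primes through the arithmetic square. For an ordinary commutative $\Q$-algebra $R$ and a nilpotent space $B$ of finite type, put:
\[
B(R)=\Map_{\CAlg(\Sp)}(\Z^B,R)\simeq\Map_{\CAlg_\Q}(\Q^B,R).
\]
Then $B(\Q)$ is the rationalization of $B$, and maps $X\rightarrow B(R)$ correspond to maps of commutative algebras $\Q^B\rightarrow R^X$. Let $\bA=\Q\otimes\prod_pW_p$. A point of $B\pc$ gives a ring map $\Z^B\rightarrow W_p^B\simeq W_p^{B\pc}\rightarrow W_p$ by evaluation. Together these define a natural map:
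\[
c:\prod_pB\pc\longrightarrow B(\bA),
\]
whose restriction to $B$ is the composite $B\rightarrow B(\Q)\rightarrow B(\bA)$. The first part of the next lemma is Sullivan's Hasse principle \cite{Sul}.

\begin{lem}\label{lem: descent}
Let $X$ be a finite complex and let $B$ be a truncated nilpotent space of finite type.
\begin{enumerate}[label=\upshape\textbf{(\roman*)}]
\item\label{desc1} The map $[X,B]\rightarrow\prod_p[X,B\pc]$ is injective.
\item\label{desc2} Its image contains every $\hat b:X\rightarrow\prod_pB\pc$ for which the following two composites are homotopic:
\[
X\stackrel{c\hat b}\longrightarrow B(\bA)\rightrightarrows B(\bA\otimes_\Q\bA).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We use induction along a finite principal refinement of the Postnikov tower. Assume the lemma for $B$, and let $B'$ be the fiber of a map $B\rightarrow K(\pi,m+1)$, where $m\geq 1$ and $\pi$ is finitely generated abelian. This fiber sequence is preserved by $p$-completion, which replaces $\pi$ by $\pi\otimes\Z_p$. By the Eilenberg--Moore theorem it is also preserved by each functor $(-)(R)$, which replaces $\pi$ by $\pi\otimes R$. The map $c$ induces the evident map on these coefficient groups.

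Let $b':X\rightarrow B'$ be a map with image $b:X\rightarrow B$, and put $H=H^m(X;\pi)$. Acting on $b'$ identifies the set of classes in $[X,B']$ over $[b]$ with the cokernel $M$ of the homomorphism induced by the $k$-invariant:
\[
\partial:\pi_1(\Map(X,B),b)\longrightarrow H.
\]
In the same way, the corresponding sets for $(B')\pc$ and $B'(R)$ are the cokernels of maps $\partial_p$ and $\partial_R$ with targets $H\otimes\Z_p$ and $H\otimes R$. These identifications are compatible with $c$ and with change of $R$. We claim that the cokernels are $M\otimes\Z_p$ and $M\otimes R$.

The component of $b$ in $\Map(X,B)$ is nilpotent of finite type. Its $p$-completion and its rationalization are the corresponding components of $\Map(X,B\pc)$ and $\Map(X,B(\Q))$; see \cite[V.5 and VI.7]{BK}. This proves the claim for $\partial_p$ and $\partial_\Q$. For general $R$, put $A=\Q^B$. Since $\Q^{S^1}$ is a trivial square-zero extension of $\Q$, loops in a space of maps of commutative $\Q$-algebras are derivations. So there are bijections, natural in $(B,b)$ and $R$:
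\[
\pi_1(\Map(X,B(R)),b)\cong\pi_1\Hom_A(\bL_{A/\Q},R^X)\cong\pi_1\Hom_A(\bL_{A/\Q},\Q^X)\otimes R.
\]
The second one holds because $X$ is finite and $A$ is a finite cell algebra. For $K(\pi,m+1)$, whose cochain algebra is free, they give the usual identification with $H\otimes R$. By naturality, $\partial_R$ is obtained from the $\Q$-linear map $\partial_\Q$ by extension of scalars. The claim follows.

The group $M$ is finitely generated, so $M\rightarrow\prod_pM\otimes\Z_p=M\otimes\widehat\Z$ is injective. This proves \ref{desc1} for $B'$.

For \ref{desc2}, let $\hat b':X\rightarrow\prod_p(B')\pc$ satisfy the hypothesis. So does its image in $\prod_pB\pc$, which therefore comes from some $b:X\rightarrow B$. The obstruction to lifting $b$ lies in the finitely generated group $H^{m+1}(X;\pi)$. It vanishes after tensoring with each $\Z_p$, so it is zero. Choose a lift $b'$. Then $\hat b'$ corresponds to an element $z\in M\otimes\widehat\Z$. By hypothesis, its two images in $M\otimes\bA\otimes_\Q\bA$ agree, so its image in $M\otimes\bA$ lies in $M\otimes\Q$. As $\Q\otimes\widehat\Z\rightarrow\bA$ is injective, the image of $z$ in $M\otimes\Q\otimes\widehat\Z$ lies in $M\otimes\Q$ as well. The arithmetic square of $M$ is a pullback, so $z\in M$. Acting on $b'$ by $z$ gives a map which induces $\hat b'$.
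\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: integral}]
By Theorem \ref{thm: truncated}, the base change of $u$ to $\Lambda_p$ is induced by a map $b_p:X\rightarrow B\pc$. Let $\hat b=(b_p)_p$. It suffices to check the hypothesis of Lemma \ref{lem: descent}\ref{desc2}.

For a commutative ring spectrum $R$, the functor $\Hom(-,R)$ is lax symmetric monoidal. So $u$ gives a map of $\E_n$-rings $u^*:R^B\rightarrow R^X$, naturally in $R$. The ring $W_p$ is a $p$-complete $\Lambda_p$-algebra, so for $R=W_p$ this map depends only on the base change of $u$ to $\Lambda_p$. Hence it is homotopic to $b_p^*$ as a map of $\E_n$-rings. Take the product over all primes and pass to $\bA$. We find that the map of commutative rings $\Z^B\rightarrow\bA^X$ corresponding to $c\hat b$ is homotopic, as a map of $\E_n$-rings, to:
\[
\Z^B\stackrel{u^*}\longrightarrow\Z^X\longrightarrow\bA^X.
\]
The two maps $\Z\rightarrow\bA\rightrightarrows\bA\otimes_\Q\bA$ are equal. Therefore the two maps of commutative algebras $\Q^B\rightrightarrows(\bA\otimes_\Q\bA)^X$ induced by $c\hat b$ are homotopic as maps of associative algebras.

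By \cite[Theorem 1.5]{CPRW2}, over a field of characteristic zero the forgetful functor from the homotopy category of unital commutative dg algebras to that of unital associative dg algebras is faithful. So the two maps are homotopic as maps of commutative algebras. This is the required hypothesis.
\end{proof}

Once $b$ is known, the remaining problem is linear in our range of dimensions. We can thus test its solvability over the rings $W_p$.

\begin{proof}[Proof of Theorem \ref{thm: main}]
In both parts the condition on coalgebras is clearly necessary. Let $q:Y\rightarrow B=\tau_{\leq n-1}Y$ be the Postnikov truncation. Its fibers $F_\beta$ are $(n-1)$-connected and of finite type. By the classical Freudenthal theorem, the maps $F_\beta\rightarrow Q_\bS F_\beta$ are $(2n-1)$-connected.

We prove \ref{main1}. Let $f$ be a map of $\E_n$-coalgebras, and let $b:X\rightarrow B$ be the map given by Theorem \ref{thm: integral} for $u=\bS[q]\circ f$. The maps $F_\beta\rightarrow Y$ and $F_\beta\rightarrow *$ induce a homomorphism of finitely generated abelian groups:
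\[
\varphi:\pi_0\Big(\lim_{x\in X}\bS[F_{b(x)}]\Big)\longrightarrow\big[\bS[X],\bS[Y]\big]\times\big[\bS[X],\bS\big].
\]
Let $1$ denote the counit of $\bS[X]$. We claim that $(f,1)$ is in the image of $\varphi$.

Fix a prime $p$. By the choice of $b$, the base change of $f$ can be made a map $\Lambda_p[X]\rightarrow\Lambda_p[Y]$ of coalgebras over $\Lambda_p[B]$. Proposition \ref{prop: comodules} then gives a point of $\lim_xQ_{\Lambda_p}F_{b(x)}$. Its class in $\pi_0\lim_x\Lambda_p[F_{b(x)}]$ maps to the base change of $f$ by Proposition \ref{prop: comodules}\ref{rho2}, and to $1$ by the definition of $Q_{\Lambda_p}$. Limits over $X$ are finite limits, so (\ref{eq: flat}) shows that $(f,1)$ is in the image of $W_p\otimes\varphi$. Hence the class of $(f,1)$ in the cokernel of $\varphi$ vanishes after tensoring with $W_p$, for every $p$. This cokernel is finitely generated and $W_p$ is faithfully flat over $\Z_{(p)}$. So the class is zero, which proves the claim.

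A preimage of $(f,1)$ lifts to a point $\sigma$ of $\lim_xQ_\bS F_{b(x)}$. This is a section of the fibration over $X$ with fibers $Q_\bS F_{b(x)}$. The pullback $b^*Y$ maps to this fibration by a $(2n-1)$-connected map, and $\dim X\leq 2n-1$. So $\sigma$ lifts, up to homotopy, to a section of $b^*Y$, that is, to a map $g:X\rightarrow Y$ over $B$. The image under $\varphi$ of the section given by $g$ is $(\bS[g],1)$. Thus $\bS[g]\simeq f$.

We prove \ref{main2}. For $n=1$ the complex $X$ is discrete and $Y$ is connected, so assume $n\geq 2$. Apply Lemma \ref{lem: descent}\ref{desc1} to a Postnikov section of $Y$ in a degree above $\dim X$. It is then enough to show that $g$ and $g'$ are homotopic as maps to $Y\pc$, for each $p$. The map $q\pc:Y\pc\rightarrow B\pc$ is a map of nilpotent spaces. Its fibers, which we denote by $F'_\beta$, are $p$-completions of the fiber of $q$. Consider the square:
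\[
\begin{tikzcd}
\Map(X,Y\pc)\ar{r}\ar{d} & \Map_{\coAlg_n(\D_\Lambda)}(\Lambda[X],\Lambda[Y\pc])\ar{d}\\
\Map(X,B\pc)\ar{r}{\simeq} & \Map_{\coAlg_n(\D_\Lambda)}(\Lambda[X],\Lambda[B\pc]),
\end{tikzcd}
\]
where $\Lambda=\Lambda_p$ and the bottom map is an equivalence by Theorem \ref{thm: truncated}. We are given a path from $\Lambda[g]$ to $\Lambda[g']$ in the upper right corner. Its image is a path in $\Map(X,B\pc)$, along which we may transport $g'$. So we can assume that $g$ and $g'$ are lifts of the same map $b:X\rightarrow B\pc$, and that $\Lambda[g]$ and $\Lambda[g']$ are homotopic as maps of coalgebras over $\Lambda[B\pc]$.

By Proposition \ref{prop: comodules}\ref{rho1}, the lifts $g$ and $g'$ lie in the same component of $\lim_xQ_\Lambda F'_{b(x)}$. A retraction $\Lambda\rightarrow\bS\pc$ of the unit induces a natural map $Q_\Lambda F\rightarrow Q_{\bS\pc}F$ under $F$. So they also lie in the same component of $\lim_xQ_{\bS\pc}F'_{b(x)}$. The map $F'_\beta\rightarrow Q_{\bS\pc}F'_\beta$ is the $p$-completion of a $(2n-1)$-connected map of simply connected spaces of finite type, so it is $(2n-1)$-connected. As $\dim X\leq 2n-2$, the two lifts are homotopic.
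\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: classification}]
Let $f:\bS[X]\rightarrow\bS[Y]$ be an equivalence of $\E_n$-coalgebras. If $X$ is finite of dimension at most $2n-1$, Theorem \ref{thm: main}\ref{main1} gives a map $g:X\rightarrow Y$ with $\bS[g]\simeq f$. It is a homology equivalence of nilpotent spaces, hence an equivalence \cite{Dror}.

In general, put $m=2n-2$ and assume $n\geq 2$, as the case $n=1$ is trivial. Choose a CW model of $X$ with finite skeleta, and let $K$ be its $(m+1)$-skeleton. The restriction of $f$ is realized by a map $g:K\rightarrow Y$, which is bijective on $H_i$ for $i\leq m$ and surjective on $H_{m+1}$. The induced map $\tau_{\leq m}X=\tau_{\leq m}K\rightarrow\tau_{\leq m}Y$ has the same property. By the Whitehead theorem for nilpotent spaces \cite{Dror}, it is bijective on $\pi_i$ for $i\leq m$, so it is an equivalence.
\end{proof}

It remains to show that the ranges cannot be improved. We use the following theorem of Heuts and Land \cite[Theorem A and Corollary 2.12]{HL}. For a commutative ring spectrum $R$ and a pointed space $P$, the augmented $\E_n$-$R$-algebra $R^{\Sigma^nP}$ is the trivial square-zero extension of $R$ by its augmentation ideal, naturally in $P$. Dualizing, we obtain:
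\begin{enumerate}[label=$(\ast)$]
\item\label{HL} On finite pointed complexes, the functor $P\mapsto\bS[\Sigma^nP]$ to $\E_n$-coalgebras factors through $\Sigma^\infty$. A stable map $\lambda$ is sent to a coalgebra map with underlying map $\id_\bS\oplus\Sigma^n\lambda$.
\end{enumerate}

\begin{ex}\label{ex: KP}
Theorem \ref{thm: main}\ref{main1} fails in dimension $2n$. The reflection map $\RP^n\rightarrow SO(n+1)$ defines a stable vector bundle on $\Sigma\RP^n$ with $w_{n+1}\neq 0$. Its Thom spectrum is the cofiber of a map $\lambda:\Sigma^\infty\RP^n\rightarrow\bS$, which is a form of the Kahn--Priddy map \cite{KP}. In particular $\Sq^{n+1}$ is nonzero on the bottom class of this cofiber. By \ref{HL}, we have a map of $\E_n$-coalgebras:
\[
\id_\bS\oplus\Sigma^n\lambda:\bS[\Sigma^n\RP^n]\longrightarrow\bS[S^n].
\]
Suppose it were induced by a map $g:\Sigma^n\RP^n\rightarrow S^n$. The cofiber of $g$ would be a space in which $\Sq^{n+1}$ is nonzero on a class of degree $n$, and this is impossible. Notice that the target $S^n$ is $(n-1)$-connected. So assuming Freudenthal's hypothesis together with ours does not enlarge the range.
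\end{ex}

\begin{ex}\label{ex: Snaith}
Choose $N\in\{n+2,n+3\}$ such that $N+1$ is not a power of $2$. Let $P$ be the second stage of May's filtration of $\Omega^{N-1}\Sigma^{N-1}S^2$ \cite{May}. It is a simply connected finite complex of dimension $N+2$, and $D=P/S^2$ is $\Sigma^2\RP_2^N$, where $\RP_2^N=\RP^N/\RP^1$. By Snaith's splitting \cite{Snaith}, $P$ is stably equivalent to $S^2\vee D$. So \ref{HL} gives an equivalence of $\E_n$-coalgebras:
\[
\bS[\Sigma^nP]\simeq\bS[S^{n+2}\vee\Sigma^nD].
\]
We claim that no map $\Sigma^nP\rightarrow S^{n+2}$ has degree $\pm1$ on the bottom cell. The two complexes, which have dimension at most $2n+5$, are then not homotopy equivalent.

Such a map would be adjoint to a map $r:P\rightarrow\Omega^nS^{n+2}$ which is bijective on $H^2(-;\Z)$. For both spaces, $H^4(-;\Z)$ is infinite cyclic and the square of a generator of $H^2$ is twice a generator. This is seen by restricting to the second stage of the James construction on $S^2$, using that $\RP_2^3\simeq S^2\vee S^3$. So $r$ is bijective on $H^4(-;\Z)$. Passing to the second Snaith summands, we obtain a stable map $\RP_2^N\rightarrow\RP_2^{n+1}$ of degree $\pm1$ on the bottom cell.

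Compose it with the inclusion into $\RP_2^\infty$, and write $t^i\mapsto a_it^i$ for the effect on mod $2$ cohomology, for $2\leq i\leq N$. Then $a_2=1$, and $a_N=0$ because $N>n+1$. By the choice of $N$, there is $s\geq 2$ with $2^s\leq N\leq 2^{s+1}-2$. We have:
\[
\Sq^{2^{s-1}}\cdots\Sq^2t^2=t^{2^s},\qquad\Sq^1t^{2^s-1}=t^{2^s},\qquad\Sq^{N-2^s+1}t^{2^s-1}=t^N.
\]
These give $a_2=a_{2^s}=a_{2^s-1}=a_N$, a contradiction.

Now carry out the construction with $n+1$ in place of $n$, and let $\delta:D\rightarrow S^3$ be the connecting map of $S^2\rightarrow P\rightarrow D$. It is stably null. By \ref{HL}, the map $\Sigma^n\delta$ and the constant map induce homotopic maps of $\E_n$-coalgebras. However $\Sigma^n\delta$ is essential, since its cofiber $\Sigma^{n+1}P$ does not retract onto its bottom cell. Its source has dimension at most $2n+6$, so Theorem \ref{thm: main}\ref{main2} fails in that range.
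\end{ex}

\begin{ex}\label{ex: coefficients}
Let $R$ be a commutative ring spectrum, and suppose that a nonzero element $\alpha\in\pi_j\bS$ with $j>0$ vanishes in $\pi_jR$. Represent it by a map $S^{2j+2}\rightarrow S^{j+2}$ with cofiber $C$, and let $C'=S^{j+2}\vee S^{2j+3}$. The reduced cochains of $C$ and $C'$ are equivalent $R$-modules. By the theorem of Heuts and Land, $R^{\Sigma^nC}$ and $R^{\Sigma^nC'}$ are equivalent $\E_n$-$R$-algebras. Yet $\Sigma^nC$ and $\Sigma^nC'$ are not even stably equivalent, because their stable homotopy groups in degree $n+2j+2$ have different orders. Their dimension is $n+2j+3$. Thus, for large $n$, Theorem \ref{thm: classification} has no analogue over $\Z$, $MU$, $ko$ or $tmf$.
\end{ex}

\begin{thebibliography}{CPRW24}

\bibitem[BB24]{BB}
Tom Bachmann and Robert Burklund, \emph{$\mathbb E_\infty$-coalgebras and $p$-adic homotopy theory}, arXiv:2402.15850.

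\bibitem[BK72]{BK}
A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math., vol. 304, Springer, 1972.

\bibitem[Bou79]{Bou}
A.~K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology \textbf{18} (1979), 257--281.

\bibitem[CPRW22]{CPRW2}
Ricardo Campos, Dan Petersen, Daniel Robert-Nicoud, and Felix Wierstra, \emph{Commutative homotopical algebra embeds into non-commutative homotopical algebra}, arXiv:2211.02387.

\bibitem[CPRW24]{CPRW1}
Ricardo Campos, Dan Petersen, Daniel Robert-Nicoud, and Felix Wierstra, \emph{Lie, associative and commutative quasi-isomorphism}, Acta Math. \textbf{233} (2024), 195--238.

\bibitem[Dro71]{Dror}
Emmanuel Dror, \emph{A generalization of the Whitehead theorem}, Symposium on Algebraic Topology, Lecture Notes in Math., vol. 249, Springer, 1971, pp.~13--22.

\bibitem[Dwy74]{Dwyer}
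W.~G. Dwyer, \emph{Strong convergence of the Eilenberg--Moore spectral sequence}, Topology \textbf{13} (1974), 255--265.

\bibitem[Fra13]{Francis}
John Francis, \emph{The tangent complex and Hochschild cohomology of $\mathcal E_n$-rings}, Compos. Math. \textbf{149} (2013), 430--480.

\bibitem[Heu21]{Heuts}
Gijs Heuts, \emph{Goodwillie approximations to higher categories}, Mem. Amer. Math. Soc. \textbf{272} (2021), no.~1333.

\bibitem[HL24]{HL}
Gijs Heuts and Markus Land, \emph{Formality of $\mathbb E_n$-algebras and cochains on spheres}, arXiv:2407.00790.

\bibitem[HS16]{HS}
Kathryn Hess and Brooke Shipley, \emph{Waldhausen $K$-theory of spaces via comodules}, Adv. Math. \textbf{290} (2016), 1079--1137.

\bibitem[Kle05]{Klein}
John~R. Klein, \emph{Moduli of suspension spectra}, Trans. Amer. Math. Soc. \textbf{357} (2005), 489--507.

\bibitem[KP72]{KP}
Daniel~S. Kahn and Stewart~B. Priddy, \emph{Applications of the transfer to stable homotopy theory}, Bull. Amer. Math. Soc. \textbf{78} (1972), 981--987.

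\bibitem[KW07]{KW}
John~R. Klein and E.~Bruce Williams, \emph{Homotopical intersection theory I}, Geom. Topol. \textbf{11} (2007), 939--977.

\bibitem[Lur11]{DAG}
Jacob Lurie, \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, 2011, preprint.

\bibitem[Lur17]{HA}
Jacob Lurie, \emph{Higher algebra}, September 2017, electronic book.

\bibitem[Lur18]{Ell}
Jacob Lurie, \emph{Elliptic cohomology II: Orientations}, 2018, preprint.

\bibitem[Man01]{Man01}
Michael~A. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology \textbf{40} (2001), 43--94.

\bibitem[Man06]{Man06}
Michael~A. Mandell, \emph{Cochains and homotopy type}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{103} (2006), 213--246.

\bibitem[Man10]{Man10}
Michael~A. Mandell, \emph{Cochains and homotopy theory}, lecture at the Fields Institute, August 2010, \url{https://mmandell.pages.iu.edu/talks/Fields100831.talk.pdf}.

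\bibitem[May72]{May}
J.~P. May, \emph{The geometry of iterated loop spaces}, Lecture Notes in Math., vol. 271, Springer, 1972.

\bibitem[MP12]{MP}
J.~P. May and K.~Ponto, \emph{More concise algebraic topology}, University of Chicago Press, 2012.

\bibitem[Nik26]{Nik}
Thomas Nikolaus, \emph{The generalized Segal conjecture and the coalgebraic Frobenius}, arXiv:2611.33372.

\bibitem[P\'er20]{Per}
Maximilien P\'eroux, \emph{Coalgebras in the Dwyer--Kan localization of a model category}, arXiv:2006.09407.

\bibitem[PS19]{PS}
Maximilien P\'eroux and Brooke Shipley, \emph{Coalgebras in symmetric monoidal categories of spectra}, Homology Homotopy Appl. \textbf{21} (2019), 1--18.

\bibitem[Ram23]{Ramzi}
Maxime Ramzi, \emph{Separability in homotopical algebra}, arXiv:2305.17236.

\bibitem[Rie23]{Riedel}
Florian Riedel, \emph{On the deformation theory of $\mathbb E_\infty$-coalgebras}, 2023, preprint.

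\bibitem[Sna74]{Snaith}
V.~P. Snaith, \emph{A stable decomposition of $\Omega^nS^nX$}, J. London Math. Soc. (2) \textbf{7} (1974), 577--583.

\bibitem[Sul74]{Sul}
Dennis Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. (2) \textbf{100} (1974), 1--79.

\bibitem[Yua23]{Yuan}
Allen Yuan, \emph{Integral models for spaces via the higher Frobenius}, J. Amer. Math. Soc. \textbf{36} (2023), 107--175.

\end{thebibliography}

\end{document}
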